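\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PO}{\cP_\Omega}
\newcommand{\PT}{\cP_T}
\newcommand{\PTp}{\cP_{T^\perp}}
\newcommand{\bT}{\bar\Theta}
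\newcommand{\tT}{\tilde\Theta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Convex Relaxation at the Threshold:\\ Sharp Matrix Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many randomly placed entries nuclear norm minimization needs in
order to recover an $n\times n$ matrix of rank $r$ and coherence $\mu$. The
order $\mu nr\log n$ was established recently. We determine the leading
constant. The critical fraction of observed entries is
$p_*=1-(nr)^{-\mu r/n}$, which amounts to about $\mu nr\log(nr)$ entries when
$p_*$ is small. At rate $(1+\eps)p_*$ the convex program recovers any given
such matrix with high probability, whatever $r$ and $\mu$ are. At rate
$(1-\eps)p_*$ no method can do so, for instance whenever $\mu\ge2$.

We also show that the logarithmic oversampling is a feature of the worst case.
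If the singular vectors are uniformly random, then $Cn(r+\log n)$ entries
suffice for exact recovery by the same program. This holds for all ranks and
is optimal up to the numerical constant $C$.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $M\in\R^{n_1\times n_2}$ have rank $r$, and suppose that each entry is
revealed independently with probability $p$. Write $\Omega$ for the set of
revealed positions and $\PO$ for the map that sets all other entries to zero.
Cand\`es and Recht \cite{CR} proposed to reconstruct $M$ by solving
\begin{equation}\label{eq:cvx}
 \text{minimize }\|X\|_*\qquad\text{subject to }\PO X=\PO M,
\end{equation}
where $\|X\|_*$ is the sum of the singular values. We say that \eqref{eq:cvx}
\emph{recovers} $M$ if $M$ is its only solution. The program is tractable and
uses no knowledge of the rank. The question addressed here is whether these
advantages have any cost in the number of observations.

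\subsection{Minimal sampling}

Let $M=U\Sigma V^*$ be the compact singular value decomposition, and let
$u_i,v_j\in\R^r$ be the rows of $U,V$. We say that $M$ has \emph{coherence at
most $\mu$} if
\begin{equation}\label{eq:coh}
 \max_i\|u_i\|^2\le \mu r/n_1,\qquad \max_j\|v_j\|^2\le \mu r/n_2 .
\end{equation}
Throughout,
\[
 n:=\max(n_1,n_2),\qquad \gamma:=\frac{\mu r}{\min(n_1,n_2)},\qquad
 p_*:=1-(nr)^{-\gamma}.
\]
Here is the origin of $p_*$. Under \eqref{eq:coh}, the $r$ columns of $V$ may
live on disjoint blocks of $1/\gamma$ coordinates each. To determine $M$, each
of the $n$ rows must then be sampled in each of the $r$ blocks. The expected
number of missed pairs is $nr(1-p)^{1/\gamma}$, and this equals one at $p=p_*$.

\subsection{Main results}

Our first theorem says that this elementary obstruction accounts for the whole
sample complexity of \eqref{eq:cvx}.

\begin{theorem}[Matrix completion at the threshold]\label{thm:main}
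For every $\eps>0$ there is an $n_0=n_0(\eps)$ with the following property. Let
$n\ge n_0$, and let $M$ be a fixed matrix of rank $r$ and coherence at most
$\mu$. If
\[
 p\ge(1+\eps)\,p_*,
\]
then \eqref{eq:cvx} recovers $M$ with probability at least $1-(nr)^{-\eps/2}$.
\end{theorem}

Nothing further is assumed about $r$, $\mu$, the shape of $M$, or its singular
values. Since $p_*\le\gamma\log(nr)$, it suffices that the expected number
$m=pn_1n_2$ of observations obey
\begin{equation}\label{eq:m}
 m\ge(1+\eps)\,\mu nr\log(nr).
\end{equation}
Theorem \ref{thm:lower} below shows that the constant $1$ is optimal for every
method of recovery.

Typical matrices have no block structure, and for them the product $r\log n$
can be replaced by a sum. In the \emph{random orthogonal model} of
\cite{CR,CT}, $U$ and $V$ are independent uniformly distributed $n\times r$
matrices with orthonormal columns. They are independent of $\Omega$, and the
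positive singular values are arbitrary.

\begin{theorem}[Matrix completion, random orthogonal model]\label{thm:haar}
There is a numerical constant $C$ such that, in the random orthogonal model,
\eqref{eq:cvx} recovers $M$ with probability at least $1-n^{-3}$ whenever
\[
 m=pn^2\ge C\,n\,(r+\log n).
\]
\end{theorem}

Thus, once $r\ge\log n$, a bounded number of observations per degree of freedom
gives exact recovery. This includes ranks proportional to $n$.

\subsection{Comparison with other works}

Cand\`es and Tao \cite{CT} proved recovery from $C\mu_s^2nr\log^6n$ entries,
where $\mu_s$ is their strong incoherence parameter. Strong incoherence implies
\eqref{eq:coh} with $\mu=1+\mu_s/\sqrt r$, so \eqref{eq:m} replaces their bound
by $(1+\eps)(r+\mu_s\sqrt r)\,n\log(nr)$. Gross \cite{Gross} and Recht
\cite{Recht} lowered the power of the logarithm to two. Chen \cite{Chen} did so
under \eqref{eq:coh} alone, and Ding and Chen \cite{DC} obtained
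$C\mu nr\log n\log(2\mu r)$.

The closest results are those of Hariri \cite{Hariri} and of Yan, Cao, Tong,
Zhang, Lu, Hu and Zhou \cite{Yan}. Both prove that $C\mu nr\log n$ entries
suffice, with $C=2^{38}$ in \cite{Hariri} and an unspecified constant in
\cite{Yan}, and both give lower bounds of the same order. Their proofs use that
$p^{-1}\PO$ is close to the identity on the tangent space at $M$. This fails
near $p_*$, where some rows receive only a small fraction of their expected
share of samples in some direction.

For the random orthogonal model with $r\ge\log n$, these two papers give
$Cnr\log n$, so Theorem \ref{thm:haar} gains a factor $\log n$. The abstract of
\cite{CT} describes $nr\log n$ as necessary for a random matrix. The lower bound
in that paper is proved for block matrices, and Theorem \ref{thm:haar} shows
that it does not extend to the random orthogonal model when $r\to\infty$. For
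bounded rank, Keshavan, Montanari and Oh \cite{KMO} obtained exact recovery
from $O(n\log n)$ entries by a nonconvex method. For fixed rank, rigidity
theory gives the threshold $n\log n$ for unique completability of generic
matrices; see \cite{GJJV}.

\subsection{Lower bounds}

The next statement refines the missed-row argument of \cite{CT}. Counting
missed blocks in every row turns their $\log n$ into $\log(nr)$.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $n_1\ge n_2$, $\mu>1$ and $\gamma\le1$. Assume that
$r\lceil1/\gamma\rceil\le n_2$, which is automatic if $\mu\ge2$ or if $1/\gamma$
is an integer. Let $0<\eps<1$ and $p\le(1-\eps)p_*$. For every estimator,
randomized or not, there is a matrix of rank $r$ and coherence at most $\mu$
that it recovers with probability at most $\exp(-\eps(nr)^\eps)$.
\end{theorem}

Theorem \ref{thm:haar} is optimal up to the value of $C$. Indeed, if
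$np\le\frac12\max(r,\log n)$, then with high probability some row has fewer
than $r$ observed entries. That row can then be changed within the row space
without affecting the data.

\subsection{Notation}

Padding $M$ with zero rows or columns preserves the bounds
$\|u_i\|^2,\|v_j\|^2\le\gamma$, and recovery of the padded matrix implies
recovery of $M$. In the upper bounds we therefore take $n_1=n_2=n$. We put
$L:=\log n$ and assume that $n$ is large.

The spectral, Frobenius, Schatten and largest-entry norms are $\|\cdot\|$,
$\|\cdot\|_F$, $\|\cdot\|_{S_q}$ and $\|\cdot\|_\infty$. The largest Euclidean
norm of a row or column of $Z$ is $\|Z\|_{\infty,2}$. Calligraphic operators on
matrices carry the norm induced by $\|\cdot\|_F$. Positions in $[n]^2$ are
denoted $\om,\nu$, and $e_\om$ is the corresponding matrix unit. The rows of
$\alpha\in\R^{n\times r}$ are $\alpha_i\in\R^r$. We write $Z^{\circ2}$ for the
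entrywise square, $X^{[2]}:=XX^*\oplus X^*X$, and $m_q(X):=(\E|X|^q)^{1/q}$.

The notation $\lesssim$ hides constants, which in Sections
\ref{sec:strategy}--\ref{sec:kacz} may depend on $\eps$. A bound holds
\emph{with overwhelming probability} (w.o.p.) if, for each fixed $A$, the
constants can be chosen so that it fails with probability at most $n^{-A}$ for
large $n$, uniformly in the deterministic data. Such bounds survive unions over
polynomially many events. By Markov's inequality they also survive conditioning
on typical values of some of the variables. Only one large value of $A$ is
needed in the end. Note that $X\lesssim m_q(X)$ w.o.p.\ if $q\ge L$. The
standard inequalities (I1)--(I5) that we use are stated in the Appendix.

\section{Lower bounds}

We prove Theorem \ref{thm:lower}. Let $\ell=\lceil1/\gamma\rceil$, and let the
columns of $V$ be the normalized indicators of $r$ disjoint blocks of size
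$\ell$ in $[n_2]$. Let $U_0\in\R^{n\times r}$ have orthonormal columns and all
squared row norms equal to $r/n$; such a matrix exists by the Schur--Horn
theorem. Since $\mu>1$, every $X$ in a small cube centered at $U_0$ gives a
matrix $XV^*$ of rank $r$ and coherence at most $\mu$. Draw $X$ uniformly from
this cube.

If row $i$ is not sampled in block $l$, then $X_{il}$ is independent of the
data and has a continuous law. The estimator is then correct with probability
zero. These $nr$ events are independent. Since $1-p\ge\eps$ and
$1-p\ge(1-p_*)^{1-\eps}$, each has probability
\[
 (1-p)^\ell\ge(1-p)^{1+1/\gamma}\ge\eps\,(nr)^{-1+\eps}.
\]
The success probability, averaged over $X$, is thus at most
$\exp(-\eps(nr)^\eps)$. Some $X$ does no better than the average. \qed

\section{Strategy and Novelty}\label{sec:strategy}

This section reduces Theorem \ref{thm:main} to three estimates, which are
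proved in Sections \ref{sec:moments}--\ref{sec:kacz}.

\subsection{Duality}

Let $E=UV^*$ and $T=\{\alpha V^*+U\beta^*:\alpha,\beta\in\R^{n\times r}\}$. We
can always take $V^*\beta=0$, and then the two terms are orthogonal. With
$P_U=UU^*$ and $P_V=VV^*$ we have $\PTp X=(I-P_U)X(I-P_V)$, so
$\|\PTp X\|\le\|X\|$. By \cite[Lemma 3.1]{CR}, \eqref{eq:cvx} recovers $M$ if
$\PO$ is injective on $T$ and there is a matrix $Y$ with
\begin{equation}\label{eq:cert}
 \PO Y=Y,\qquad \PT Y=E,\qquad \|\PTp Y\|<1 .
\end{equation}
A \emph{right inverse on $\Omega$} is a linear map $\cA:T\to\R^{n\times n}$ with
$\PO\cA=\cA$ and $\PT\cA Z=Z$. Its existence implies the injectivity, because
$\|Z\|_F^2=\ip{\cA Z}{\PO Z}$ for $Z\in T$.

\subsection{Splitting the sample}

Say that a Bernoulli sample of rate $1-e^{-\tau}$ has \emph{intensity} $\tau$.
Intensities add under independent unions. Put $\tau_*=\gamma\log(nr)$. Since
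\[
 0\le1-p\le1-(1+\eps)p_*\le(1-p_*)^{1+\eps},
\]
the intensity of $\Omega$ is at least $(1+\eps)\tau_*$, and
$\tau_*\le\log(1+1/\eps)$. We may therefore assume that $\Omega$ contains
independent samples $\Omega_0,\Omega',\Omega_1,\dots,\Omega_7$ of intensities
\[
 \tau_0=(1+0.8\eps)\tau_*,\qquad \tau'=0.1\eps\tau_*,\qquad
 \tau_1=\dots=\tau_7=\eps\tau_*/70 .
\]
The rates $p_0$ of $\Omega_0$ and $p_1$ of $\Omega_1,\dots,\Omega_7$ obey
\begin{equation}\label{eq:regime}
 1/n\le\gamma\lesssim1/L,\qquad p_0\asymp p_1\asymp\gamma L,\qquad 1-p_0\gtrsim1 .
\end{equation}

\subsection{Profiles}

Let $P_{\om\nu}=\ip{e_\om}{\PT e_\nu}$. Then
$\sum_\nu P_{\om\nu}^2=\|\PT e_\om\|_F^2\le2\gamma$ and $|P_{\om\nu}|\le2\gamma$.
Hence
\[
 (\cS w)_\om:=\frac1{2\gamma}\sum_\nu P_{\om\nu}^2\,w_\nu
\]
is a symmetric substochastic operator. We apply it to both scalar-valued and
matrix-valued arrays.

A \emph{profile} is a nonnegative $n\times n$ array whose row and column sums
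are at most one. An example is $E^{\circ2}/\gamma$. \emph{The operator $\cS$
maps profiles to profiles.} Indeed, for $\nu=(i',j')$, row $i$ of $\PT e_\nu$
has squared norm at most $(P_U)_{ii'}^2+\gamma1_{i=i'}$. Summing against a
profile gives at most $2\gamma$, and columns are treated alike.

A \emph{family} $B=(B_\om)$ consists of positive semidefinite $2n\times2n$
matrices. It defines the seminorm
\[
 |Z|_B:=\Bigl\|\sum_\om Z_\om^2B_\om\Bigr\|^{1/2}.
\]
For the family $B^{\rm id}_\om=e_\om^{[2]}$ this is $\|Z\|_{\infty,2}$. For a
linear map $\cA$ on $T$ and a profile $w$, put
\[
 B^\cA_\om:=(\PTp\cA\PT e_\om)^{[2]},\qquad
 \var(\cA,w):=\Bigl\|\sum_\om w_\om B^\cA_\om\Bigr\| .
\]
Finally, let $\|Z\|_\sharp:=\max(\|Z\|,\gamma^{-1/2}\|Z\|_{\infty,2})$.

\subsection{Key estimates}

The first estimate is the only one that involves the sharp constant. It is
allowed to lose a small power of $n$.

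\begin{proposition}[A right inverse at the threshold]\label{prop:crude}
There are a linear map $\cA_0$ and an event $\cG$, depending only on $\Omega_0$
and auxiliary randomness, with $\P(\cG)\ge1-\frac12(nr)^{-\eps/2}$ and the
following properties.
\begin{enumerate}
\item[(i)] On $\cG$, $\cA_0$ is a right inverse on $\Omega_0$.
\item[(ii)] Always, $\|\cA_0\|^2\lesssim1/(\gamma L)$.
\item[(iii)] For each fixed $c>0$ and each deterministic $Z\in T$, w.o.p.\
$\|\cA_0Z\|\le n^c\|Z\|_\sharp$.
\end{enumerate}
\end{proposition}

The second estimate spends $\Omega'$ to make the loss polylogarithmic.

\begin{proposition}[Variance reduction]\label{prop:kacz}
Fix $0<\eta\le1/10$. There is a linear map $\cA_1$, independent of
$\Omega_1,\dots,\Omega_7$, with the following properties.
\begin{enumerate}
\item[(i)] W.o.p., if $\cG$ holds then $\cA_1$ is a right inverse on
$\Omega_0\cup\Omega'$.
\item[(ii)] Always, $\|\cA_1\|^2\lesssim(\eta+1/L)/\gamma$, with a constant
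independent of $\eta$.
\item[(iii)] For each deterministic profile $w$, w.o.p.\
$\var(\cA_1,w)=O_\eta(L^5)$.
\end{enumerate}
\end{proposition}

The third estimate removes the remaining logarithms. Its point is that no
logarithm multiplies the first term on the right.

\begin{lemma}[Square functions]\label{lem:square}
Let $X=\sum_kX_k$ be a sum of independent centered $n\times n$ matrices with
$\|X_k\|_F\le R$. Suppose that $\E\ip XH^2\le v^2\|H\|_F^2$ for all $H$. If
$\max_\om\|B_\om\|\le b$ and $q=\lceil L\rceil$, then
\[
 m_q(|X|_B^2)\lesssim\Bigl\|\sum_\om(\E X_\om^2)B_\om\Bigr\|+b\,(Lv^2+L^2R^2).
\]
For a centered Gaussian matrix $X$ the same holds with $R=0$.
\end{lemma}

\subsection{The dual certificate}

We now prove Theorem \ref{thm:main}. Let $\cQ_k=p_1^{-1}\cP_{\Omega_k}-\cI$, and
define
\[
 Z_0=E,\qquad Z_k=-\PT\cQ_kZ_{k-1},\qquad
 Y=\sum_{k=1}^7p_1^{-1}\cP_{\Omega_k}Z_{k-1}+\cA_1Z_7 .
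\]
When $\cA_1$ is a right inverse, $Y$ obeys the first two conditions in
\eqref{eq:cert}. Moreover,
\begin{equation}\label{eq:perp}
 \|\PTp Y\|\le\sum_{k=1}^7\|\cQ_kZ_{k-1}\|+\|\PTp\cA_1Z_7\| .
\end{equation}

Condition on $\cA_1$ and $Z_{k-1}$, and suppose that
$\|Z_{k-1}\|_\infty\lesssim\gamma$, as is true for $k=1$. Each entry of $Z_k$ is
a sum of independent terms of size $O(\gamma/L)$ with total variance
$O(\gamma^2/L)$. So w.o.p.\ $\|Z_k\|_\infty\lesssim\gamma$. Lemma
\ref{lem:square} applies to $Z_k$ with $v^2\lesssim\gamma/L$,
$R^2\lesssim\gamma/L^2$ and
$\E(Z_k)_\om^2\lesssim L^{-1}(\cS Z_{k-1}^{\circ2})_\om$. For each family $B$
bounded by $b$, it gives w.o.p.
\begin{equation}\label{eq:step}
 |Z_k|_B^2\lesssim L^{-1}|Z_{k-1}|_{\cS B}^2+\gamma b .
\end{equation}

Take $B=B^{\rm id}$ first. Since $\cS$ preserves profiles, induction gives
$\|Z_k\|_{\infty,2}^2\lesssim\gamma$ for $k\le7$. By (I2), the sum in
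\eqref{eq:perp} is then $O(L^{-1/2})$.

Next take $B=B^{\cA_1}$, for which $b\lesssim\eta+1/L$. Applying \eqref{eq:step}
to $B,\cS B,\dots,\cS^5B$ gives
\[
 |Z_6|_B^2\lesssim L^{-6}\gamma\var\bigl(\cA_1,\cS^6(E^{\circ2}/\gamma)\bigr)+\gamma b
 \lesssim\gamma\bigl(\eta+O_\eta(1/L)\bigr).
\]
Given $Z_6$ and $\cA_1$, the matrix $\PTp\cA_1Z_7$ is a sum of independent
centered terms indexed by the positions. They have norm $O(\sqrt b/L)$, and the
variance parameter is at most $|Z_6|_B^2/p_1$. By (I1), w.o.p.
\[
 \|\PTp Y\|\le C\sqrt\eta+O_\eta(L^{-1/2}),
\]
where $C$ does not depend on $\eta$. Choose $\eta$ so that $C\sqrt\eta\le1/2$.
The total failure probability is at most
$\frac12(nr)^{-\eps/2}+n^{-\eps-1}\le(nr)^{-\eps/2}$. \qed

\subsection{Novelty}

The last seven steps above are Gross's golfing scheme \cite{Gross}, tracked in
the row and column norms introduced by Chen \cite{Chen}. The new work lies in
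the right inverse to which the scheme hands its residual.

Near $p_*$, some rows need almost all of their samples, so the main sample
cannot be cut into batches. We alternate exact least-squares corrections of
rows and of columns, each of which uses nearly all of $\Omega_0$. To keep the
steps independent, we color the rows and columns and never return to a used
color. Recording only the \emph{set} of used colors leaves $n^{o(1)}$ cases.
This device is borrowed from the color-coding algorithm of Alon, Yuster and
Zwick \cite{AYZ}. The steps are estimated by iterating a noncommutative
Rosenthal inequality in a mixed norm, as is done for independent batches in
\cite{Yan}. The factor $n^{o(1)}$ is then removed by a variant of the randomized
Kaczmarz iteration of Strohmer and Vershynin \cite{SV}.

\section{Moments}\label{sec:moments}

\subsection{Square functions}

Let $W$ be a random array with $\E\ip WH^2\le v^2\|H\|_F^2$ for all $H$, and let
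$N_\om$ be fixed symmetric matrices. Then
\begin{equation}\label{eq:bessel}
 \E\Bigl(\sum_\om W_\om N_\om\Bigr)^2\preceq v^2\sum_\om N_\om^2 .
\end{equation}
To see this, apply the hypothesis to each coordinate of
$\sum_\om W_\om N_\om x$. For deterministic $W$ we may take $v=\|W\|_F$.

\begin{proof}[Proof of Lemma \ref{lem:square}]
Let $I$ be a uniformly random set of indices, and let $X^I=\sum_{k\in I}X_k$.
Then
\[
 \sum_\om X_\om^2B_\om=\sum_k\sum_\om(X_k)_\om^2B_\om
 +4\E_I\sum_\om X^I_\om X^{I^c}_\om B_\om .
\]
The first term is a sum of independent positive semidefinite matrices of norm
at most $bR^2$. By (I1), its norm has $m_q$ at most a constant times
$\|\sum_\om(\E X_\om^2)B_\om\|+LbR^2$.

For the second term, fix $I$ and condition on $X^{I^c}$. Apply
\eqref{eq:bessel} with $N_\om=X^{I^c}_\om B_\om$. The summands, indexed by
$k\in I$, have norm at most $R\sqrt b\,|X^{I^c}|_B$, and the variance parameter
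is at most $v^2b\,|X^{I^c}|_B^2$. Put $x=m_{2q}(|X|_B)$. Jensen's inequality
gives $m_q(|X^{I^c}|_B)\le x$, so (I1) yields
\[
 x^2\lesssim\Bigl\|\sum_\om(\E X_\om^2)B_\om\Bigr\|+LbR^2
 +\sqrt b\,(v\sqrt L+RL)\,x .
\]
Solving for $x$ proves the claim. The Gaussian case follows from the central
limit theorem.
\end{proof}

\subsection{Sums over partitions}

For $\mathbf i\in[n]^q$, let $\ker\mathbf i$ be the partition of $[q]$ into the
level sets of $\mathbf i$.

\begin{lemma}\label{lem:part}
Let $P_1,\dots,P_n$ be positive semidefinite $k\times k$ matrices with
$\|P_i\|\le R$ and $\|\sum_iP_i\|\le xR$. If $\pi$ is a partition of $[q]$ with
$a$ blocks, then
\[
 \Bigl|\sum_{\ker\mathbf i=\pi}\tr(P_{i_1}\cdots P_{i_q})\Bigr|\le kR^q(x+q)^a .
\]
\end{lemma}

\begin{proof}
First sum over all $\mathbf i$ that are constant on the blocks of $\pi$. We use
the matrix-unit construction of \cite[Lemma A.1]{Hariri}, where it is credited
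to Albar, Junge and Zhao. Give each block its own tensor factor with basis
$e_0,\dots,e_n$. At the first, intermediate and last positions of a block,
insert respectively
\[
 \sum_iP_i\otimes e_0e_i^*,\qquad \sum_iP_i\otimes e_ie_i^*,\qquad
 \sum_iP_i\otimes e_ie_0^* .
\]
For a singleton block, insert $\sum_iP_i$. The sum of the products
$P_{i_1}\cdots P_{i_q}$ is the compression of the product of these operators to
$e_0\otimes\dots\otimes e_0$. The three operators have norms at most
$\sqrt xR$, $R$ and $\sqrt xR$. So the trace is at most $kR^qx^a$ in absolute
value.

M\"obius inversion in the partition lattice now imposes $\ker\mathbf i=\pi$. It
replaces $x^a$ by
$\sum_{\pi'\ge\pi}|\text{M\"ob}(\pi,\pi')|\,x^{|\pi'|}=x(x+1)\cdots(x+a-1)$.
\end{proof}

\subsection{The interaction between rows and columns}

For a Bernoulli sample of rate $p$, let $D_i$ be the diagonal matrix indicating
the observed positions in row $i$. Define
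\begin{equation}\label{eq:K}
 \cK\alpha:=\sum_i(p^{-1}D_i-I)V\alpha_iu_i^*,\qquad\alpha\in\R^{n\times r}.
\end{equation}
Exchanging the roles of rows and columns gives the adjoint $\cK^*$.

\begin{lemma}\label{lem:cross}
If $p\asymp\gamma L$, then w.o.p.\ $\|\cK\|\lesssim L^{-1/2}$.
\end{lemma}

\begin{proof}
We compare with a small dense matrix, following Bandeira and van Handel
\cite{BvH}. Let $q=\lceil L\rceil$. After symmetrization, which costs a factor
two, the $r\times r$ blocks of $\cK$ are
$p^{-1}\zeta_{ij}1_{(i,j)\in\Omega}\,u_iv_j^*$, with independent signs
$\zeta_{ij}$.

Expand $\E\tr(\cK^*\cK)^q$ over closed walks $i_1,j_1,\dots,i_q,j_q$, and group
the walks by their shape $(\ker\mathbf i,\ker\mathbf j)$. Only shapes in which
every edge is traversed an even number of times contribute. Suppose that such a
shape has $a$ rows and $b$ columns. It is connected, so it has at least $a+b-1$
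edges, and its scalar expectation is at most $p^{a+b-1-2q}$. The remaining
factor is $\tr(\prod_tu_{i_t}u_{i_t}^*)\tr(\prod_tv_{j_t}v_{j_t}^*)$. Apply
Lemma \ref{lem:part} to each trace, with $R=\gamma$ and $x=1/\gamma$. This gives
\[
 \E\tr(\cK^*\cK)^q\le\frac{r^2}p\Bigl(\frac\gamma p\Bigr)^{2q}
 \sum_{\text{even shapes}}d_0^{\,a+b},\qquad d_0=p/\gamma+pq\lesssim L .
\]
Let $W$ be a $d\times d$ matrix of independent signs, where
$d=\lceil d_0\rceil+q$. Each even shape occurs at least $d_0^{a+b}$ times in
$\E\tr(WW^*)^q$, and this expectation is at most $d\,(Cd)^q$. Thus
$m_{2q}(\|\cK\|)\lesssim(\gamma/p)\sqrt L\lesssim L^{-1/2}$.
\end{proof}

\section{A right inverse at the threshold}\label{sec:color}

This section proves Proposition \ref{prop:crude}. Every definition for rows has
a \emph{mirror} version, in which rows and columns, and $U$ and $V$, are
exchanged. The matrices $D_i$ and the operator $\cK$ refer to $\Omega_0$.

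\subsection{First step: local inverses}

Let $\rho,\delta\in(0,1/2)$ be small constants, chosen below. Put
\[
 k_0=\lceil8L/\log L\rceil,\qquad N=\lceil k_0/\rho\rceil .
\]
Then $N=o(L)$ and $4^N=n^{o(1)}$. Give every row and every column an
independent uniform color in $[N]$. For $S\subset[N]$ with $|S|\le k_0$, let
$J_S$ be the set of columns with color in $S$. Let $D_i^S$ be $D_i$ with the
positions in $J_S$ erased.

The diagonal entries $\chi_j$ of $D_i^S$ are independent Bernoulli variables of
mean $p'\ge(1-\rho)p_0$. For $\theta>0$, convexity of the logarithmic moment
generating function gives
\[
 \log\E e^{-\theta\chi_jv_jv_j^*/\gamma}\preceq
 \log(1-p'+p'e^{-\theta})\,v_jv_j^*/\gamma .
\]
Since $\sum_jv_jv_j^*=I$, (I3) yields
\[
 \P\bigl(\lambda_{\min}(V^*D_i^SV)\le\delta p_0\bigr)\le
 r\exp\Bigl(\frac{\theta\delta p_0+\log(1-sp_0)}\gamma\Bigr),
 \qquad s=(1-\rho)(1-e^{-\theta}).
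\]
Now $\log(1-sp_0)\le-\tau_0+(1-s)p_0/(1-p_0)$, $p_0\le\tau_0$ and
$1-p_0\gtrsim1$. Choose $\theta$ large, and then $\rho$ and $\delta$ small, all
in terms of $\eps$. The probability is then at most $r(nr)^{-1-0.7\eps}$.

Call $(i,S)$ \emph{good} if $\lambda_{\min}(V^*D_i^SV)>\delta p_0$ and if this
event has conditional probability at least $1/2$ given $J_S$. By Markov's
inequality, the second requirement at most triples the failure probability. Let
$\cG$ be the event that all pairs $(i,S)$ and all their mirror versions are
good, and that the bound of Lemma \ref{lem:cross} holds. A union bound over at
most $2n2^N$ pairs gives $\P(\cG)\ge1-\frac12(nr)^{-\eps/2}$.

For a good pair, set
\[
 G_i^S=(V^*D_i^SV)^{-1},\qquad \Theta_i^S=D_i^SVG_i^S,\qquad
 \bT^S=\E[\Theta_i^S\mid J_S,\ (i,S)\text{ good}],\qquad
 \tT_i^S=\Theta_i^S-\bT^S .
\]
For a pair that is not good, set $\tT_i^S=0$. If $J_S$ rules out goodness, also
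set $\bT^S=0$. The matrix $\bT^S$ does not depend on $i$, and $\bT^\emptyset$ is
deterministic.

Given $J_S$, the matrices $\tT_i^S$ are independent, identically distributed and
centered. They vanish on the rows indexed by $J_S$, and $V^*\tT_i^S=0$. For a
good pair we have $\Theta_i^S(\Theta_i^S)^*\preceq D_i^S/(\delta p_0)$, and row
$j$ of $\Theta_i^S$ has norm at most $\chi_j\sqrt\gamma/(\delta p_0)$. Drop $i$
and $S$, write $\tT_{(j)}$ and $\bT_{(j)}$ for the $j$th rows, and take
expectations given $J_S$. We obtain
\begin{gather}
 \|\bT\|\lesssim1,\qquad \|\bT_{(j)}\|\lesssim\sqrt\gamma,\qquad
 \|\E\tT\tT^*\|\lesssim1,\label{eq:loc1}\\
 \|\tT\|^2\lesssim1/p_0,\qquad \|\tT_{(j)}\|\lesssim\sqrt\gamma/p_0,\qquad
 \E\|\tT_{(j)}\|^2\lesssim\gamma/p_0 .\label{eq:loc2}
\end{gather}

\begin{lemma}\label{lem:contract}
On $\cG$, each map $\cK^S\alpha:=\sum_i\tT_i^S\alpha_iu_i^*$ has norm
$O(L^{-1/2})$.
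\end{lemma}

\begin{proof}
Let $Q$ be the orthogonal projection onto the vectors that vanish on $J_S$ and
are orthogonal to the columns of $V$. Then
\[
 \tT_i^S=Q\tT_i^S=Q(D_i-p_0I)VG_i^S-Q\bT^S .
\]
Since $\|p_0G_i^S\|\le1/\delta$, the first term contributes at most
$\|\cK\|/\delta$. The second contributes at most $\|Q\bT^S\|$. For a unit vector
$x$, Jensen's inequality gives
\[
 \|(\bT^S)^*Qx\|^2\le2(\delta p_0)^{-2}
 \E\bigl[\|V^*(D_i-p_0I)Qx\|^2\bigm|J_S\bigr]
 \le\frac{2\gamma}{\delta^2p_0}\lesssim\frac1L .\qedhere
\]
\end{proof}

\subsection{Second step: alternating corrections}

A \emph{state} of level $k$, where $0\le k\le k_0$, is a pair $\sigma=(S,S')$ of
subsets of $[N]$ with $|S|=\lceil k/2\rceil$ and $|S'|=\lfloor k/2\rfloor$. The
rows with color in $S$ and the columns with color in $S'$ are \emph{finished} in
this state. There are at most $N^k$ states of level $k$, and at most $4^N$ in
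all.

Given $\alpha\in\R^{n\times r}$, attach a residual $R^\sigma\in\R^{n\times r}$ to
each state. Start with $R^{(\emptyset,\emptyset)}=\alpha$. At odd levels put
\begin{equation}\label{eq:rec}
 R^{(S,S')}=-\sum_{a\in S}\ \sum_{i\text{ of color }a}
 \tT_i^{S'}R_i^{(S\setminus\{a\},S')}u_i^* .
\end{equation}
At positive even levels use the mirror formula, which removes a color from
$S'$. At odd levels, $R^\sigma$ vanishes at the indices of finished columns, and
$V^*R^\sigma=0$. At positive even levels it vanishes at the indices of finished
rows, and $U^*R^\sigma=0$.

For a state of even level define
\[
 Y^\sigma=R^\sigma(\bT^{S'})^*+\sum_ie_i\bigl(\tT_i^{S'}R_i^\sigma\bigr)^*,
 \qquad Z^\sigma=\PT\bigl(R^\sigma(\bT^{S'})^*\bigr).
\]
Use the mirror definitions at odd levels.

Assume for the rest of this subsection that $\cG$ holds. At even levels, row $i$
of $Y^\sigma$ is $\Theta_i^{S'}R_i^\sigma$. Hence $Y^\sigma$ is supported on
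$\Omega_0$, and $\|Y^\sigma\|_F\lesssim p_0^{-1/2}\|R^\sigma\|_F$. The same
conclusions hold at odd levels. Since $V^*\bT=I$, we have $Z^\sigma=R^\sigma V^*$
at positive even levels, and likewise $Z^\sigma=U(R^\sigma)^*$ at odd levels.
Since $V^*\tT=0$, at even levels
\[
 \PT Y^\sigma=Z^\sigma+U\Bigl(\sum_i\tT_i^{S'}R_i^\sigma u_i^*\Bigr)^* .
\]
Split the last sum by the color of $i$, which lies outside $S$. Each piece
occurs exactly once in \eqref{eq:rec} at the next level. The mirror statement
holds at odd levels, so the sum over levels telescopes. With
$Y(\alpha):=\sum_{\text{level}<k_0}Y^\sigma$, we get
\begin{equation}\label{eq:tele}
 \PT Y(\alpha)=\PT\bigl(\alpha(\bT^\emptyset)^*\bigr)-\sum_{\text{level }k_0}Z^\sigma .
\end{equation}

The right side of \eqref{eq:rec} is $-\cK^{S'}$ applied to a sum of pieces with
disjoint row supports. Lemma \ref{lem:contract} therefore gives
\[
 \sum_{\text{level }k}\|R^\sigma\|_F^2\le(C/L)^k\|\alpha\|_F^2 .
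\]
By the Cauchy--Schwarz inequality and $N=o(L)$,
\begin{align*}
 \|Y(\alpha)\|_F&\lesssim p_0^{-1/2}\sum_k(CN/L)^{k/2}\|\alpha\|_F
 \lesssim p_0^{-1/2}\|\alpha\|_F,\\
 \sum_{\text{level }k_0}\|Z^\sigma\|_F&\le2^N(C/L)^{k_0/2}\|\alpha\|_F
 \le n^{-4+o(1)}\|\alpha\|_F .
\end{align*}

Given $Z\in T$, put
\begin{equation}\label{eq:ab}
 \alpha=ZV,\qquad\beta=Z^*U-\bT^\emptyset\alpha^*U .
\end{equation}
Then $V^*\beta=0$ and $Z=\PT(\alpha(\bT^\emptyset)^*)+U\beta^*$, as one checks by
multiplying by $V$ on the right and by $U^*$ on the left. Let $Y'(\beta)$ be the
mirror of the whole construction. Because $V^*\beta=0$, the first term in its
version of \eqref{eq:tele} is $U\beta^*$. Set $\cA'Z=Y(\alpha)+Y'(\beta)$. We have
shown that on $\cG$,
\[
 \|\cA'\|\lesssim p_0^{-1/2},\qquad\|\PT\cA'-\cI_T\|\le n^{-3}.
\]
Define $\cA_0=\cA'(\PT\cA')^{-1}$ on $\cG$, and $\cA_0=0$ otherwise. This proves
(i) and (ii). On $\cG$ we also have $\|\cA_0Z-\cA'Z\|\le\|Z\|$. It remains to
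prove (iii) for $\cA'$, which is defined for every outcome.

\subsection{Third step: the spectral norm}

Fix an even integer $q\ge4$. Constants in this subsection may depend on $q$. On
$\R^{n\times r}$ introduce the norm
\[
 \|R\|_\star^q=\|R\|_{S_q}^q+\gamma^{1-q/2}\sum_i\|R_i\|^q .
\]
Let $\mathcal F_\sigma$ record which rows and columns are finished in $\sigma$,
their colors, and all observations in them. By induction, $R^\sigma$ is
$\mathcal F_\sigma$-measurable. Given $\mathcal F_\sigma$, the unfinished rows
have independent colors, uniform among the unused ones. The observations in
unfinished rows and unfinished columns are still independent Bernoulli
variables.

\begin{lemma}\label{lem:piece}
Let $\sigma=(S,S')$ have even level, let $R=R^\sigma$, and let $a\notin S$. Put
\[
 X=\sum_iX_i,\qquad X_i=1_{\{i\text{ has color }a\}}\,y_iu_i^*,\qquad
 y_i=\tT_i^{S'}R_i .
\]
Then $\E[\|X\|_\star^q\mid\mathcal F_\sigma]\lesssim(NL)^{-q/2}\|R\|_\star^q$.
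\end{lemma}

\begin{proof}
All expectations are conditional on $\mathcal F_\sigma$. The $X_i$ are
independent and centered, and each indicator has mean at most $2/N$. Normalize
$\|R\|_\star=1$, so that $\sum_i\|R_i\|^q\le\gamma^{q/2-1}$. We will use
\eqref{eq:regime} and the inequality $N^{-1}L^{1-q}\le(NL)^{-q/2}$, which holds
because $N\le L$.

We bound the three terms that (I4) gives for $\E\|X\|_{S_q}^q$. First,
\[
 \sum_i\E X_i^*X_i\preceq \frac{C}{Np_0}\sum_i\|R_i\|^2u_iu_i^* .
\]
The map $x\mapsto\sum_ix_iu_iu_i^*$ has norm at most $1$ from $\ell_\infty$ to
$S_\infty$, and at most $\gamma$ from $\ell_1$ to $S_1$. By interpolation, the
first term is at most a constant times
$(Np_0)^{-q/2}\gamma\sum_i\|R_i\|^q\lesssim(NL)^{-q/2}$.

Second, $\sum_i\E X_iX_i^*\preceq(2\gamma/N)\,\E\tT R^*R\,\tT^*$. By
\eqref{eq:loc1} and \eqref{eq:loc2}, the completely positive map
$H\mapsto\E\tT H\tT^*$ has norm $O(1/p_0)$ on both $S_1$ and $S_\infty$. It has
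the same bound on $S_{q/2}$, so the second term is also $O((NL)^{-q/2})$.

Third,
\[
 \sum_i\E\|X_i\|_{S_q}^q\lesssim N^{-1}(\gamma/p_0)^{q/2}\gamma^{q/2-1}
 \lesssim N^{-1}L^{1-q}.
\]

We turn to the rows of $X$. Let $M_j=\E\tT_{(j)}\tT_{(j)}^*$, an $r\times r$
matrix. Then $\tr M_j\lesssim\gamma/p_0$ and $\|\sum_jM_j\|\lesssim1/p_0$.
Applying (I4) to each row $X_{(j)}$ gives
\[
 \sum_j\E\|X_{(j)}\|^q\lesssim
 \Bigl(\frac\gamma N\Bigr)^{q/2}\sum_j\bigl(\tr(R^*RM_j)\bigr)^{q/2}
 +\frac{\gamma^{q/2}}N\sum_{i,j}\E|(y_i)_j|^q .
\]
By Jensen's inequality,
$(\tr(R^*RM_j))^{q/2}\le(\tr M_j)^{q/2-1}\tr((R^*R)^{q/2}M_j)$. So the first sum
on the right is $O((\gamma/p_0)^{q/2-1}/p_0)$. By \eqref{eq:loc2},
\[
 \sum_j|(y_i)_j|^q\lesssim(\sqrt\gamma/p_0)^{q-2}p_0^{-1}\|R_i\|^q .
\]
After multiplication by $\gamma^{1-q/2}$, the two contributions are
$O((NL)^{-q/2})$ and $O(N^{-1}L^{1-q})$.
\end{proof}

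Each residual is a sum of at most $k_0$ pieces covered by Lemma \ref{lem:piece}
or its mirror. Since $k_0/\sqrt{NL}\to0$, induction on the level gives
\[
 m_q(\|R^\sigma\|_\star)\le\|\alpha\|_\star\qquad\text{for every state }\sigma .
\]
Given $\mathcal F_\sigma$, the second term in $Y^\sigma$ is a sum of independent
centered rows. By (I1), \eqref{eq:loc1} and \eqref{eq:loc2}, w.o.p.
\[
 \|Y^\sigma\|\lesssim L\bigl(\|R^\sigma\|+p_0^{-1/2}\max_i\|R_i^\sigma\|\bigr)
 \lesssim Ln^{1/q}\|R^\sigma\|_\star .
\]
By \eqref{eq:loc1}, the matrices in \eqref{eq:ab} obey
$\|\alpha\|_\star,\|\beta\|_\star\lesssim n^{1/q}\|Z\|_\sharp$. Now apply Markov's
inequality to each of the $n^{o(1)}$ states of the two constructions. Outside an
event of probability $n^{-A}$, we get
$\|\cA'Z\|\le n^{(A+4)/q}\|Z\|_\sharp$. The map $\cA'$ does not depend on $q$, so
we may take $q$ large in terms of $A$ and $c$. This proves (iii). \qed

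\section{Variance reduction}\label{sec:kacz}

This section proves Proposition \ref{prop:kacz}. Except in the proof of (ii),
constants may depend on $\eta$.

\subsection{The iteration}

Let $\om_1,\om_2,\dots$ be independent uniform positions. We realize $\Omega'$ as
the set of the first $\Pi$ of them, where $\Pi$ is an independent Poisson
variable of mean $\tau'n^2$. W.o.p.\ $\Pi\ge m':=\lfloor\tau'n^2/2\rfloor$. Put
$\kappa=\eta/(2\gamma)$, $h=\kappa/n^2$ and $O_t=\{\om_1,\dots,\om_t\}$. For
$Z_0\in T$ define
\[
 \Lambda_t=h\cP_{O_{t-1}}+\kappa1_{\{\om_t\notin O_{t-1}\}}\cP_{\{\om_t\}},\qquad
 Z_t=Z_{t-1}-\PT\Lambda_tZ_{t-1},
\]
and
\[
 \cB Z_0=\sum_{t\le m'}\Lambda_tZ_{t-1},\qquad \cA_1Z_0=\cB Z_0+\cA_0Z_{m'} .
\]
Thus each position receives at most one large step, while
$\E_{t-1}\Lambda_t=h\cI$. Property (i) follows by telescoping.

Since $\|\PT\Lambda_t\PT\|\le h+\eta\le1$, we have
\[
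 \|Z_t\|_F^2\le\|Z_{t-1}\|_F^2-\ip{Z_{t-1}}{\Lambda_tZ_{t-1}} .
\]
In particular, $Z_0\mapsto Z_t$ is a contraction of $T$. The total weight that
the $\Lambda_t$ put on any one position is at most
$\kappa+m'h\le\kappa(1+\tau')$. The Cauchy--Schwarz inequality in each entry now
gives $\|\cB\|^2\le\kappa(1+\tau')$. Together with Proposition
\ref{prop:crude}(ii), this proves (ii).

Let $\Delta_t$ be the conditionally centered version of
$\kappa1_{\{\om_t\notin O_{t-1}\}}(Z_{t-1})_{\om_t}e_{\om_t}$. Then
\begin{equation}\label{eq:mart}
 Z_t=(1-h)Z_{t-1}-\PT\Delta_t,\qquad \PTp\cB Z_0=\PTp\sum_{t\le m'}\Delta_t .
\end{equation}

\subsection{Decay of square functions}

\begin{lemma}\label{lem:decay}
Fix $Z_0\in T$, $z>0$ and a family $B$ with $\|B_\om\|\le1$. Put
\[
 \tilde B=\sum_{k\ge0}2^{-k}\cS^kB,\qquad
 g_t=2(1-h)^t|Z_0|_{\tilde B}^2+C_1L^2z^2/\gamma,
\]
where $C_1$ is a large constant. W.o.p., $|Z_t|_B^2\le g_t$ for every $t\le m'$
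such that $\max_{s<t}\|Z_s\|_\infty\le z$.
\end{lemma}

\begin{proof}
We have $B_\om\preceq\tilde B_\om$, $\|\tilde B_\om\|\le2$ and
$(\cS\tilde B)_\om\preceq2\tilde B_\om$. Let
$\Gamma_t=\sum_\om(Z_t)_\om^2\tilde B_\om$. With $Z=Z_{t-1}$ and $W=\PT\Delta_t$,
\[
 \Gamma_t=(1-h)^2\Gamma_{t-1}-2(1-h)\sum_\om Z_\om W_\om\tilde B_\om
 +\sum_\om W_\om^2\tilde B_\om .
\]
The middle term is centered. Since
$\E_{t-1}W_\om^2\le h\eta(\cS Z^{\circ2})_\om$, the last term has conditional
mean at most $2h\eta\Gamma_{t-1}$. Hence
$\E_{t-1}\Gamma_t\preceq(1-h)\Gamma_{t-1}$. With
$N_t=\Gamma_t-\E_{t-1}\Gamma_t$, this gives
\begin{equation}\label{eq:duh}
 0\preceq\Gamma_t\preceq(1-h)^t\Gamma_0+\sum_{s\le t}(1-h)^{t-s}N_s .
\end{equation}

Put $\varrho=z^2/\gamma$, and suppose that $\|Z\|_\infty\le z$ and
$\|\Gamma_{t-1}\|\le g_{t-1}$. Then $\|W\|_F^2\lesssim\varrho$ and
$\E_{t-1}\ip WH^2\lesssim h\varrho\|H\|_F^2$. We use \eqref{eq:bessel} for the
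middle term above. The last term is positive semidefinite, with norm
$O(\varrho)$ and conditional mean of norm $O(hg_{t-1})$. Therefore
\[
 \|N_t\|\lesssim\sqrt{\varrho g_{t-1}},\qquad
 \|\E_{t-1}N_t^2\|\lesssim h\varrho g_{t-1}.
\]
Stop the process at the first time $s$ with $\|Z_s\|_\infty>z$ or
$\|\Gamma_s\|>g_s$. Note that $(1-h)^{t-s}g_s\le g_t$ for $s\le t$. For fixed
$t$, the stopped sum in \eqref{eq:duh} thus has increments
$O(\sqrt{\varrho g_t})$ and variance parameter $O(\varrho g_t)$. By (I1) its norm
is w.o.p.\ $O(L\sqrt{\varrho g_t})$, which is at most $g_t/2$ for large $C_1$.
Also $(1-h)^t\|\Gamma_0\|\le g_t/2$. After a union bound over $t$, the condition
$\|\Gamma_t\|>g_t$ does not occur up to and including the stopping time.
\end{proof}

\subsection{Proof of Proposition \ref{prop:kacz}(iii)}

For a profile $w$ and fresh independent signs $\zeta_\om$, put
$Z_w=\PT\sum_\om\zeta_\om\sqrt{w_\om}\,e_\om$. By (I1), w.o.p.\
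$\|Z_w\|\lesssim\sqrt L$. Each row or column of $Z_w$ is a Rademacher series
whose expected squared norm is at most $2\gamma$, because $\cS w$ is a profile.
By the Khintchine--Kahane inequality, w.o.p.
\begin{equation}\label{eq:Zw}
 \|Z_w\|_\sharp\lesssim\sqrt L .
\end{equation}
For any $\cA$ independent of the signs,
\begin{equation}\label{eq:varsign}
 \var(\cA,w)=\bigl\|\E_\zeta(\PTp\cA Z_w)^{[2]}\bigr\|\le\E_\zeta\|\PTp\cA Z_w\|^2 .
\end{equation}
For $\cA=\cA_0$ or $\cA_1$, the quantity $\|\cA Z_w\|$ is always polynomially
bounded. So a bound on $\|\PTp\cA Z_w\|^2$ that holds w.o.p.\ passes to
$\var(\cA,w)$, up to an additive $1$. In particular, Proposition
\ref{prop:crude}(iii) gives, for each fixed $c>0$ and each deterministic
profile $w$,
\begin{equation}\label{eq:var0}
 \var(\cA_0,w)\le n^c\quad\text{w.o.p.}
\end{equation}
It suffices to show that w.o.p.\ $\|\PTp\cA_1Z_w\|\lesssim L^{5/2}$.

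Run the iteration from $Z_0=Z_w$. By the contraction property, each entry of
$Z_t$ equals $\ip{Z_w}X$ for some $X\in T$ that is independent of the signs and
obeys $\|X\|_F^2\le2\gamma$. Write $X=\alpha V^*+U\beta^*$ with $V^*\beta=0$. Then
$X_{ij}^2\le2\gamma(\|\alpha_i\|^2+\|\beta_j\|^2)$, and so
$\sum_\om w_\om X_\om^2\le4\gamma^2$. By Hoeffding's inequality, w.o.p.
\[
 \max_{t\le m'}\|Z_t\|_\infty\le z:=C\gamma\sqrt L .
\]
We now condition on the signs and on $\cA_0$, and apply Lemma \ref{lem:decay}
twice. In each use of (I1), the martingale is stopped as soon as this entrywise
bound or the conclusion of the lemma fails.

Take $B=B^{\rm id}$ first. By \eqref{eq:Zw}, $g_t\lesssim\gamma L^3$. The
martingale $\sum_t\Delta_t$ has increments $O(\kappa z)=O(\sqrt L)$. Its variance
parameter is at most $h\kappa\sum_tg_{t-1}\lesssim L^4$, since $m'h\lesssim L$.
By (I1) and \eqref{eq:mart}, w.o.p.\ $\|\PTp\cB Z_w\|\lesssim L^{5/2}$.

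Next take $B=B^{\cA_0}$, which is bounded by $O(1/L)$. Let $c=\eta\eps/50$, so
that $(1-h)^{m'}\le n^{-c}$. By \eqref{eq:Zw}, the array
$\sum_k2^{-k}\cS^k(Z_w^{\circ2})$ is $O(\gamma L)$ times a profile, and it is
independent of $\cA_0$. Thus \eqref{eq:var0} gives
$|Z_w|_{\tilde B}^2\lesssim\gamma Ln^c$, and hence $g_{m'}\lesssim\gamma L^3$. By
\eqref{eq:mart},
\[
 \PTp\cA_0Z_{m'}=(1-h)^{m'}\PTp\cA_0Z_w
 -\sum_{t\le m'}(1-h)^{m'-t}\PTp\cA_0\PT\Delta_t .
\]
The first term has norm $O(\sqrt L)$ by Proposition \ref{prop:crude}(iii). The
sum has increments $O(\sqrt L)$ and variance parameter at most
\[
 h\kappa\sum_t(1-h)^{2(m'-t)}g_{t-1}\lesssim\kappa g_{m'}\lesssim L^3 .
\]
By (I1) its norm is $O(L^2)$. This proves Proposition \ref{prop:kacz}, and
completes the proof of Theorem \ref{thm:main}. \qed

\section{The random orthogonal model}

We now prove Theorem \ref{thm:haar}. The only earlier results needed are Lemmas
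\ref{lem:square} and \ref{lem:part}.

\subsection{Reductions}

Suppose that $\|M+M'\|_*=\|M\|_*+\|M'\|_*$ and that \eqref{eq:cvx} recovers
$M+M'$. Then it also recovers $M$, because $\|M+H\|_*\le\|M\|_*$ implies
$\|M+M'+H\|_*\le\|M+M'\|_*$. By appending $\lceil L\rceil$ further random
singular pairs, we may thus assume that $r\ge L$.

Changing notation, let $\Omega$ contain independent samples $\Omega_0,\Omega_1$
of rate $p=d/n$, where $d=C_0r$ and $C_0$ is a large constant. Implied constants
in this section do not depend on $C_0$, and $o(1)$ refers to fixed $C_0$. Taking
the constant of the theorem large enough makes its hypothesis vacuous for small
$n$ and ensures that $p\le1/2$.

Write $U=G(G^*G)^{-1/2}$ and $V=H(H^*H)^{-1/2}$, where $G,H$ are independent
standard Gaussian $n\times r$ matrices with rows $x_i,y_j$. We use the standard
fact that the singular values of a $k\times r$ Gaussian matrix, $k\ge r$, are
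w.o.p.\ $\sqrt k+O(\sqrt r+\sqrt L)$. W.o.p.\ $\|x_i\|^2,\|y_j\|^2\lesssim r$, so
$\|u_i\|^2,\|v_j\|^2\le\gamma$ with $\gamma\lesssim r/n$.

\subsection{Sampling the tangent space}

\begin{lemma}\label{lem:rip}
W.o.p., each row and column contains at most $2d$ positions of $\Omega_0$, and
\[
 \tfrac14p\|Z\|_F^2\le\|\cP_{\Omega_0}Z\|_F^2\le4p\|Z\|_F^2
 \qquad\text{for all }Z\in T .
\]
\end{lemma}

\begin{proof}
For large $C_0$, w.o.p.\ every row and column has between $0.9d$ and $1.1d$
samples. The Gaussian singular value bound then places the spectrum of each
$V^*D_iV$, and of its mirror version, in $[p/2,2p]$. For $Z=\alpha V^*+U\beta^*$
with $V^*\beta=0$, the cross term in $p^{-1}\|\cP_{\Omega_0}Z\|_F^2$ is
$2\ip{\cK\alpha}\beta$, with $\cK$ as in \eqref{eq:K}. It thus suffices to prove
that $\|\cK\|^2\lesssim1/C_0$.

We have $\cK\cK^*=\sum_iP_i\otimes u_iu_i^*$, where
$P_i=(p^{-1}D_i-I)P_V(p^{-1}D_i-I)$. W.o.p.\ $\|P_i\|\le R:=3/p$ for all $i$.
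Given $V$, the $P_i$ are independent with $\E P_i\preceq(\gamma/p)I$. Applying
(I1) to the matrices $P_i1_{\{\|P_i\|\le R\}}$ gives $\|\sum_iP_i\|\le xR$ with
$x\lesssim r$.

Condition on the $P_i$, which are independent of $G$, and let $q=\lceil L\rceil$.
By Wick's formula, $\E\tr\prod_tx_{i_t}x_{i_t}^*$ is nonnegative and depends only
on $\ker\mathbf i$. With $d'=\lceil x\rceil+2q$, Lemma \ref{lem:part} gives
\[
 \E\tr\Bigl(\sum_iP_i\otimes x_ix_i^*\Bigr)^q
 \le nR^q\,\E\tr\Bigl(\sum_{i\le d'}x_ix_i^*\Bigr)^q\le nr\,(CRr)^q .
\]
In the middle expression the $x_i$ are $d'$ independent standard Gaussian
vectors. (Tensor estimates of this kind go back to \cite{HT}.) Since
$\|(G^*G)^{-1}\|\lesssim1/n$, we get $\|\cK\|^2\lesssim r/(np)=1/C_0$.
\end{proof}

\subsection{The certificate}

Let $\cA=\cP_{\Omega_0}(\PT\cP_{\Omega_0}\PT)^{-1}\PT$, and let
$\cQ=p^{-1}\cP_{\Omega_1}-\cI$. By Lemma \ref{lem:rip}, $\cA$ restricts to a right
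inverse on $\Omega_0$, and $\|\cA\|^2\le4/p$. Suppose that $F$ depends only on
$G,H$ and obeys $\PT F=E$. Then $Y=p^{-1}\cP_{\Omega_1}F-\cA\cQ F$ obeys the
first two conditions in \eqref{eq:cert}, and
\begin{equation}\label{eq:three}
 \|\PTp Y\|\le\|\PTp F\|+\|\cQ F\|+\|\cA\cQ F\| .
\end{equation}
We will choose $F$ so that w.o.p.\ each term is $O(C_0^{-1/2})+o(1)$. This proves
the theorem.

The last term reduces to a Gaussian matrix. Condition on $G,H,\Omega_0$. Let
$\Xi=\cA\cQ F$, and let $\Xi'$ be a copy built from an independent sample
$\Omega_1'$. If $\|\Xi-\Xi'\|\le t$ w.o.p., then $\E\|\Xi\|\le t+o(1)$, because
$\Xi$ is centered and polynomially bounded. So $\|\Xi'\|\le2t+o(1)$ with
probability at least $1/2$, and independence gives $\|\Xi\|\le3t+o(1)$ w.o.p.
Given $\Omega_*=\Omega_1\triangle\Omega_1'$, the difference $\Xi-\Xi'$ is a
Rademacher series. Up to a constant factor, the moments of its norm are bounded
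by those of
\[
 X=p^{-1}\sum_{\om\in\Omega_*}\xi_\om F_\om\,\cA e_\om ,
\]
where the $\xi_\om$ are independent standard Gaussians. Lemma \ref{lem:rip} for
$\Omega_1$ and $\Omega_1'$ gives $\|\cA\cP_{\Omega_*}\|\lesssim1$. Hence the
covariance operator of $X$ obeys
\begin{equation}\label{eq:cov}
 \operatorname{Cov}(X)\preceq Cp^{-2}\|F\|_\infty^2\,\cP_{\Omega_0}.
\end{equation}

\subsection{First case: $r\le n^{1/20}$}

By \eqref{eq:cov}, adding an independent Gaussian matrix to $X$ produces a matrix
with independent entries of variance $Cp^{-2}\|F\|_\infty^2$ on $\Omega_0$, and
zeros elsewhere. Jensen's inequality and (I2) then give
$\|X\|\lesssim p^{-1}\|F\|_\infty\sqrt d$. By (I2), $\|\cQ F\|$ obeys the same
bound. So it suffices to find $F$ with
\[
 \PT F=E,\qquad\|F\|_\infty\lesssim\sqrt r/n,\qquad\|\PTp F\|=o(1).
\]
The matrix $E$ itself is too large by a logarithmic factor. We flatten it, in
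the spirit of Kashin's representations \cite{LV}.

Let $t_{ij}$ be the cosine of the angle between $x_i$ and $y_j$. Put
$c_r=(r\E|t_{11}|)^{-1}\asymp r^{-1/2}$ and $\phi(t)=c_r\sgn(t)-t$. Then $\phi$ is
odd and bounded, and $\E\,t_{11}\phi(t_{11})=0$. Define
\[
 F^0_{ij}=c_r\|x_i\|\|y_j\|\sgn(t_{ij})/n,\qquad \Delta=F^0-GH^*/n,\qquad
 F=F^0+(E-GH^*/n)-\PT\Delta .
\]
Since $GH^*\in T$, we have $\PT F=E$ and $\PTp F=\PTp\Delta$.

Clearly $\|F^0\|_\infty\lesssim\sqrt r/n$. The singular value bounds for $G$ and
$H$ give $\|E-GH^*/n\|_\infty\lesssim\gamma\sqrt{r/n}$. Row $i$ of $\Delta H$ is
$n^{-1}\|x_i\|\sum_j\|y_j\|\phi(t_{ij})y_j$. Given $x_i$, the summands are
independent and centered, and their coordinates have subexponential norm
$O(r)$. By Bernstein's inequality, the rows of $\Delta V$ have norm
$O(r^{5/2}/n)$. The same holds for $\Delta^*U$, and
$\|U^*\Delta V\|\lesssim r^{5/2}/\sqrt n$. Hence
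$\|\PT\Delta\|_\infty\lesssim r^{7/2}n^{-3/2}$, and
$\|F\|_\infty\lesssim\sqrt r/n$ follows.

It remains to bound $\|\Delta\|\lesssim r\|\Phi\|/n$, where
$\Phi=(\phi(t_{ij}))$. By the Funk--Hecke theorem, the kernel
$\phi(\ip\cdot\cdot)$ acts on the spherical harmonics of degree $k$ as a scalar
$\lambda_k$. If $N_k$ is the dimension of that space, then
$\sum_kN_k\lambda_k^2=\E\phi(t_{11})^2\lesssim1/r$. We have $\lambda_k=0$ for
$k\le2$, and $N_k\gtrsim r^3$ for $k\ge3$. Thus
$\sum_kN_k\lambda_k^4\lesssim r^{-5}$. The quantity $n^{-4}\tr(\Phi\Phi^*)^2$ has
mean $\sum_kN_k\lambda_k^4+O(1/n)$. It changes by $O(1/n)$ when one $x_i$ or
$y_j$ is changed. The bounded differences inequality gives, w.o.p.,
\[
 \|\Delta\|^4\lesssim r^4\bigl(r^{-5}+\sqrt{L/n}\bigr)=o(1).
\]

\subsection{Second case: $r>n^{1/20}$}

Here we take $F=E$. Given $U$, the entry $E_{ij}$ has the law of
$\|u_i\|V_{j1}$. So w.o.p.\ $\|E\|_\infty\lesssim\sqrt{rL}/n$, and
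$\|E\|_\infty/p\lesssim\sqrt{L/r}$ is smaller than any fixed power of $1/L$. By
(I2), $\|\cQ E\|\lesssim C_0^{-1/2}+o(1)$.

Let $B_\om=(\cA e_\om)^{[2]}$, so that $\|B_\om\|\le8\gamma/p\lesssim1$. By (I5),
\eqref{eq:cov}, and (I1) applied to the random set $\Omega_*$,
\[
 \|X\|\lesssim p^{-1}\Bigl\|\sum_{\om\in\Omega_*}E_\om^2B_\om\Bigr\|^{1/2}+o(1)
 \lesssim p^{-1/2}|E|_B+o(1).
\]
It therefore suffices to prove that w.o.p.
\begin{equation}\label{eq:EB}
 |E|_B^2\lesssim r/n .
\end{equation}
For nonnegative weights $w$, let $\mathcal W$ denote entrywise multiplication by
$w$. The Gaussian matrix $\sum_\om\xi_\om\sqrt{w_\om}\cA e_\om$ has covariance at
most $(4/p)\|\PT\mathcal W\PT\|\cP_{\Omega_0}$. Since $\Omega_0$ has at most $2d$
positions in each row and column,
\begin{equation}\label{eq:wB}
 \Bigl\|\sum_\om w_\om B_\om\Bigr\|\le8n\,\|\PT\mathcal W\PT\| .
\end{equation}

\emph{Subcase 1: $r\le n/L$.} Take $w=E^{\circ2}$. Then $\|\PT\mathcal W\PT\|$ is
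at most twice the largest of the quantities $\|\diag(E_{i\cdot})V\|^2$ and their
mirror versions. Fix $U$ and $i$. By rotation invariance we may assume that $u_i$
is parallel to the first basis vector, and that $V$ is obtained from $H$ by
Gram--Schmidt orthogonalization. Then
\[
 \|\diag(E_{i\cdot})V\|\lesssim\sqrt\gamma\,n^{-1}\|\diag(H_{\cdot1})H\|
 \lesssim\sqrt\gamma\,n^{-1}(\sqrt n+\sqrt{rL}).
\]
Here we used $\sum_jH_{j1}^4\lesssim n$ for the first column, and (I2)
conditionally on $H_{\cdot1}$ for the others. So
$\|\PT\mathcal W\PT\|\lesssim r/n^2$, and \eqref{eq:wB} gives \eqref{eq:EB}.

\emph{Subcase 2: $r>n/L$.} Replace $U$ by $UO$, where $O$ is an independent
uniformly distributed $r\times r$ orthogonal matrix. This preserves the law of
the model and leaves $T$ and $B$ unchanged. Realize $O$ as the polar factor of a
standard Gaussian matrix $W$, so that $\E[W\mid O]=c\sqrt r\,O$ with $c\asymp1$.
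By Jensen's inequality, the moments of $|UOV^*|_B$ are bounded, up to a constant
factor, by those of $|UWV^*/\sqrt r|_B$. Apply Lemma \ref{lem:square} with
$v^2=1/r$, and \eqref{eq:wB} with $w\equiv1$. We get
\[
 |UOV^*|_B^2\lesssim\frac{\gamma^2}r\,n+\frac Lr\lesssim\frac rn .
\]
This proves \eqref{eq:EB}, and with it Theorem \ref{thm:haar}. \qed

\section{Discussion}

Theorems \ref{thm:main} and \ref{thm:lower} show that, in the worst case under
\eqref{eq:coh}, convex relaxation needs asymptotically no more observations than
an estimator with unlimited computing power. The proof also locates the
difficulty. The leading constant enters only through the smallest eigenvalues of
the $r\times r$ matrices $V^*D_i^SV$ and their mirror versions. Every other step
works at any fixed positive multiple of the rate $\gamma\log n$.

Several questions remain open. Our $n_0(\eps)$ is very large, and we do not
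determine the width of the transition. When $p_*\to1$, the hypothesis of Theorem
\ref{thm:main} is vacuous for fixed $\eps$, so we do not determine how many
entries may be \emph{missing}. The lower bound excludes $\mu=1$ and some values
of $\mu<2$. Finally, the best constant in Theorem \ref{thm:haar} is unknown.

\section{Appendix}

\subsection{Standard inequalities}

All dimensions below are at most polynomial in $n$.

\begin{description}
\item[(I1)] (Matrix Bernstein and Freedman inequalities \cite{Tropp1,Tropp2}.)
Let $X_t$ be matrix martingale differences with $\|X_t\|\le R$ and variance
parameter $\|\sum_t\E_{t-1}X_t^{[2]}\|\le\sigma^2$. Then
$m_q(\|\sum_tX_t\|)\lesssim\sigma\sqrt L+RL$ for $q\lesssim L$, and the same bound
holds w.o.p. For a Rademacher series the term $RL$ may be omitted. For
independent positive semidefinite $X_t$ of norm at most $R$, one has
$\|\sum_tX_t\|\lesssim\|\sum_t\E X_t\|+RL$ in the same two senses.

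\item[(I2)] (Bandeira and van Handel \cite{BvH}.) Let $X$ have independent
centered entries whose variances sum to at most $\sigma^2$ along each row and
column. Suppose that the entries are bounded by $R$, or are Gaussian with
variance at most $R^2$. Then $\|X\|\lesssim\sigma+R\sqrt L$, both w.o.p.\ and in
$m_q$ for $q\lesssim L$.

\item[(I3)] (Tropp \cite[Theorem 3.6]{Tropp2}.) For independent symmetric
$r\times r$ matrices $X_j$ and $\theta>0$,
\[
 \P\Bigl(\lambda_{\min}\Bigl(\sum_jX_j\Bigr)\le x\Bigr)\le
 r\exp\Bigl(\theta x+\lambda_{\max}\Bigl(\sum_j\log\E e^{-\theta X_j}\Bigr)\Bigr).
\]

\item[(I4)] (Junge and Xu \cite{JX}.) For independent centered matrices $X_i$ and
$q\ge2$,
\[
 \E\Bigl\|\sum_iX_i\Bigr\|_{S_q}^q\le C_q\Bigl(
 \tr\Bigl(\sum_i\E X_i^*X_i\Bigr)^{q/2}+\tr\Bigl(\sum_i\E X_iX_i^*\Bigr)^{q/2}
 +\sum_i\E\|X_i\|_{S_q}^q\Bigr).
\]

\item[(I5)] (Bandeira, Boedihardjo and van Handel \cite{BBvH}, combined with
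Gaussian concentration.) For a centered Gaussian matrix $X$ and $q\lesssim L$,
\[
 m_q(\|X\|)\lesssim\|\E X^{[2]}\|^{1/2}+L^{3/2}\|\operatorname{Cov}(X)\|^{1/2}.
\]
\end{description}

\subsection{The uniform model}

Suppose instead that $\Omega$ is a uniformly random set of exactly $m$ positions.
Recovery is monotone in $\Omega$, and a Bernoulli sample of mean size $m$ has at
most $m$ elements with probability at least $1/2$. As observed in \cite{CT}, the
failure probability is therefore at most twice that of the Bernoulli model with
$p=m/(n_1n_2)$. Theorems \ref{thm:main} and \ref{thm:haar} carry over with this
change.

\end{document}
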